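\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsfonts, hyperref}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\fm}{\mathfrak m}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\title[Hilbert Functions of Big Divisors]
{Hilbert Functions of Big Divisors on Varieties Regular in Codimension One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Riemann-Roch problem for a big divisor $L$ on an
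$n$-dimensional projective variety that is regular in codimension one, in
any characteristic. We prove that $h^0(mL)$ agrees with a polynomial in $m$
up to $O(m^{n-2})$, and we express the second coefficient through the
restricted volumes of $L$ along a canonical divisor. The error term is
optimal, and no Zariski decomposition or finite generation is assumed. For
surfaces this is a theorem of Zariski.

The proof adapts the method that produces the second coefficient of a
Hilbert-Kunz function. We give applications to plurigenera, to colengths of
divisorial filtrations, and to the expected vanishing orders that occur in
K-stability.
\end{abstract}

\maketitle

\section{Introduction.}\label{intro}

The purpose of this paper is to determine the second term in the growth of
the linear systems $|mL|$ of a big divisor $L$. We first recall the problem,
and then the results on Hilbert-Kunz functions that suggested our approach.

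Throughout, $X$ is a projective variety of dimension $n\ge 2$ over an
algebraically closed field $k$. The {\em Riemann-Roch problem} asks for the
behavior of the function $m\mapsto h^0(X,mL)$ for large $m$. If $L$ is
ample, this function is eventually a polynomial. For surfaces the basic
result is the following.

\begin{theorem}[Zariski~\cite{Z}]\label{Zariski}
Let $L$ be an effective divisor on a smooth projective surface $X$. Then
$h^0(X,mL)$ is the sum of a polynomial in $m$ of degree at most two and a
bounded function.
\end{theorem}

Cutkosky and Srinivas~\cite{CS} proved that the bounded function is
eventually periodic in characteristic zero. In higher dimension the limit
\[
 \vol(L)=\lim_{m\to\infty}\frac{h^0(X,mL)}{m^n/n!}
\]
always exists \cite{LM,KK}, and $L$ is called {\em big} if it is positive.
However, the volume can be irrational \cite{C1}, and a big divisor need not
have a Zariski decomposition on any birational model \cite{N}. So the proof
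of Theorem~\ref{Zariski} does not carry over.

Less is known beyond the leading term. For nef and big divisors there are
the estimates of Koll\'ar and Matsusaka \cite{KM,Ma}. For an arbitrary big
divisor, Chen~\cite{Ch} gives upper bounds with an error of order $m^{n-1}$.
In his work on K-stability, Li~\cite{Li} proposed the positive intersection
number $\langle L^{n-1}\rangle\cdot K_X$ as the {\em first Riemann-Roch
coefficient} of a big line bundle, by analogy with the nef case. To our
knowledge it has remained open for $n\ge3$ whether $h^0(X,mL)$ has a second
coefficient at all, even for smooth complex varieties.

Hilbert-Kunz functions present a similar picture. They are not polynomials
and their leading coefficients are hard to control, but they have a second
coefficient.

\begin{theorem}[Huneke-McDermott-Monsky~\cite{HMM}, Chan-Kurano~\cite{CK}]
\label{HK}
Let $(R,\fm)$ be a $d$-dimensional excellent local domain of characteristic
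$p$, regular in codimension one and with perfect residue field. Let $I$ be
an $\fm$-primary ideal. There are real numbers $\alpha,\beta$ and a
homomorphism $\tau:A_{d-1}(R)\to\mathbb R$ such that every finitely
generated torsion free module $M$ of rank $r$ satisfies
\[
 \ell(M/I^{[q]}M)=r\alpha q^d+\bigl(r\beta+\tau([M]_{d-1})\bigr)q^{d-1}
 +O(q^{d-2}),\qquad q=p^e .
\]
\end{theorem}

The idea is that changes in codimension two are invisible at this precision,
so that a module acts only through its rank and its cycle class in
codimension one. Applied to the Frobenius push-forward of $R$, this principle
controls $R$ itself. In the normal case it leads to Kurano's formula
$\beta=-\frac12\tau([\omega_R]_{d-1})$ \cite{Ku}.

We show that the same idea solves the Riemann-Roch problem to second order.
For a prime divisor $S$, let $\vol_{X|S}(L)$ be the restricted volume
\cite{ELMNP}. It is $(n-1)!$ times the upper limit of
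$(h^0(mL)-h^0(mL-S))/m^{n-1}$. For a $\QQ$-divisor $A=\sum a_SS$ put
\[
 \langle L^{n-1}\rangle\cdot A=\sum a_S\vol_{X|S}(L).
\]
On a smooth complex variety this is the positive intersection number of
\cite{BFJ}. Our main result, Theorem~\ref{main}, says that if $X$ is regular
in codimension one, $L$ is a big Cartier divisor and $\cF$ is a torsion free
sheaf of rank $r$, then
\begin{equation}\label{formula}
 h^0(X,\cF(mL))=\frac{r\vol(L)}{n!}\,m^n
 +\frac{\langle L^{n-1}\rangle\cdot\bigl(c_1(\cF)-\frac r2K_X\bigr)}{(n-1)!}\,m^{n-1}
 +O(m^{n-2}).
\end{equation}
For $n=2$ this recovers Theorem~\ref{Zariski} for big divisors. On a normal
variety we prove more. Theorem~\ref{uniform} gives
\[
 h^0(X,D)=\frac{\vol(D-\frac12K_X)}{n!}+O\bigl((\deg D)^{n-2}\bigr)
\]
uniformly for all Weil divisors $D$ that stay away from the boundary of the
big cone.

There is no third coefficient in general. On the Hirzebruch surface
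$\mathbb F_2$, the sum $L$ of the negative section and a fiber has
$h^0(mL)=\lfloor (m+2)^2/4\rfloor$. Hence for $L\boxtimes\cO(1)$ on
$\mathbb F_2\times\PP^{n-2}$, the coefficient of $m^{n-2}$ depends on the
parity of $m$. Bigness cannot be dropped either. If $P$ has order two on an
elliptic curve $C$, then the Hilbert function of $P\boxtimes\cO(1)$ on
$C\times\PP^{n-1}$ is $\binom{m+n-1}{n-1}$ for even $m$ and zero for odd $m$.

One step in the proof of Theorem~\ref{HK} has no counterpart here. In that
proof, the failure of additivity on short exact sequences is bounded in
advance by an estimate for $\operatorname{Tor}_1$. The corresponding groups
$H^1(X,\cF(mL))$ can grow like $m^n$. We bound the failure of additivity
instead by a second difference of the unknown function $h^0$. The Frobenius
map then compares $h^0$ with the volume, and the result is an inequality for
this second difference that improves itself under iteration.

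The paper is arranged as follows. Section~\ref{prelim} fixes notation and
collects elementary inequalities for differences of $h^0$.
Section~\ref{mainsec} contains the comparison with the volume, the
iteration, and the main theorems. Section~\ref{appl} treats the additive
error on short exact sequences and three further applications. The
comparison with the volume is first proved in characteristic $p$, with
constants independent of $p$. The appendix, Section~\ref{charzero},
transfers it to characteristic zero.

\section{Preliminary on Linear Systems}\label{prelim}

From now until Theorem~\ref{main}, $X$ is normal. A divisor is a Weil divisor
with integer coefficients, and $S$ denotes a prime divisor. We write
$h(D)=h^0(X,\cO_X(D))$. The limit
\[
 v(D)=\lim_{N\to\infty}h(ND)/N^n=\vol(D)/n!
\]
exists for every divisor $D$; see \cite{KK} and \cite[Section~3]{FKL}. Since
$v(ND)=N^nv(D)$, the function $v$ extends to $\QQ$-divisors. It depends only
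on the $\QQ$-linear equivalence class, and it does not decrease when an
effective $\QQ$-divisor is added.

A reflexive sheaf $\cE$ is determined by its generic fiber together with its
stalks $\cE_S$, which are lattices over the valuation rings $\cO_{X,S}$. We
form twists $\cE(D)$, duals, sums and intersections lattice by lattice, so
the results are again reflexive. We put $h(\cE)=h^0(X,\cE)$. We say that
$\cE$ is {\em generated in codimension one} if its global sections generate
every $\cE_S$. If $\cG\subset\cE$ have the same rank, the {\em cycle} of
$\cE/\cG$ is $\sum\ell(\cE_S/\cG_S)\,S$. Its class is $c_1(\cE)-c_1(\cG)$.

We fix a very ample effective divisor $H$ and a general linear projection
$\pi:X\to\PP^n$. Thus $\pi$ is finite and generically \'etale, and
$\pi^*\cO(1)\cong\cO_X(H)$. Let $Z=\sum\rho_SS$ be the ramification divisor,
defined by the map $\pi^*\omega_{\PP^n}\to\omega_X$ on the smooth locus. Then
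$Z-(n+1)H$ is a canonical divisor. All constants may depend on $X$, $H$ and
$\pi$.

Put $\deg D=D\cdot H^{n-1}$. If $A$ is effective, then
$A\le\pi^*\pi_*A\sim(\deg A)H$. So $(\deg A)H-A$ is linearly equivalent to an
effective divisor. We define
\[
 \Delta_A(D)=h(D)-h(D-A),\qquad
 \Omega_D(t)=\Delta_H(D+tH)-\Delta_H(D-tH)\quad(t\ge0).
\]
These numbers depend only on linear equivalence classes.

\begin{lemma}\label{mono}
Let $D$ be a divisor and let $A,B$ be effective divisors.

$(a)$ If $A$ and $B$ have no common component, then
$0\le\Delta_A(D)\le\Delta_A(D+B)$.

$(b)$ We have $\Delta_A(D)\le\Delta_A(D+H)$ and
$\Delta_H(D)\le\Delta_H(D+B)$. In particular, $\Omega_D$ is nonnegative and
nondecreasing.

$(c)$ There is a constant $C_0$ such that $\Delta_H(D)\le C_0m^{n-1}$
whenever $m$ is a positive integer with $\deg D\le m$.
\end{lemma}

\begin{proof}
Inside $k(X)$ we have $H^0(D)\cap H^0(D+B-A)=H^0(D-A)$. So
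$H^0(D)/H^0(D-A)$ embeds in $H^0(D+B)/H^0(D+B-A)$, which proves (a). Part (b)
follows by moving $H$ in its linear system. In (c) we may assume that $D$ is
effective. Then $\Delta_H(D)\le\Delta_H(mH)$ by (b), and $h(mH)$ is
eventually a polynomial of degree $n$.
\end{proof}

For an integer $b\ge0$, we call a divisor $B$ {\em $b$-bounded} if
$\cO_X(bH+B)$ and $\cO_X(bH-B)$ are generated in codimension one. Every
divisor is $b$-bounded for all large $b$, and $jH$ is $|j|$-bounded. The sum
of a $b$-bounded and a $b'$-bounded divisor is $(b+b')$-bounded.

\begin{lemma}\label{osc}
Let $A$ be effective of degree $a$, and let $B$ be $b$-bounded. Then for
every $D$,
\[
 |\Delta_A(D+B)-\Delta_A(D)|\le a\,\Omega_D(a+b).
\]
\end{lemma}

\begin{proof}
General members of $|bH+B|$ and $|bH-B|$ have no component in common with
$A$. By Lemma~\ref{mono}, both $\Delta_A(D+B)$ and $\Delta_A(D)$ lie between
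$\Delta_A(D-bH)$ and $\Delta_A(D+bH)$. Write $aH\sim A+A'$ with $A'$
effective. For every $D'$ we have
$\Delta_{aH}(D')=\Delta_A(D')+\Delta_{A'}(D'-A)$, and the last term does not
decrease when $H$ is added to $D'$. Hence
\[
 \Delta_A(D+bH)-\Delta_A(D-bH)\le\Delta_{aH}(D+bH)-\Delta_{aH}(D-bH).
\]
Since $\Delta_{aH}(D')=\sum_{j=0}^{a-1}\Delta_H(D'-jH)$, the right side is at
most $a\,\Omega_D(a+b)$.
\end{proof}

For a $\QQ$-divisor $A=\sum a_SS$ we put
\[
 \lambda_A(D)=\sum a_S\Delta_S(D).
\]
This expression is linear in $A$. At this stage it is not known to depend
only on the class of $A$.

\begin{lemma}\label{linear}
For each divisor $A$ there is an integer $c_A$ such that for every $D$,
\[
 |h(D+A)-h(D)-\lambda_A(D)|\le c_A\,\Omega_D(c_A).
\]
\end{lemma}

\begin{proof}
Go from $D$ to $D+A$ by adding or removing one prime divisor at a time. Each
step changes $h$ by $\pm\Delta_S(D+B)$, where $B$ lies in a finite set that
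depends only on $A$. Now apply Lemma~\ref{osc}.
\end{proof}

\section{Main Theorems}\label{mainsec}

We first compare $h$ with $v$, up to an error measured by $\Omega$
(Proposition~\ref{compare}). We then show that $\Omega$ is small on big
divisors (Proposition~\ref{small}). The main theorems follow from these two
statements.

We begin with two lemmas. The first says that enlarging a sheaf changes $h$
by an amount governed by the cycle of the quotient. The trapping of a torsion
module between two standard ones goes back to Monsky~\cite{Mo}. It is
important that the rank of the sheaves does not enter the estimate.

\begin{lemma}\label{squeeze}
Let $\cG\subset\cE$ be reflexive sheaves of the same rank, and let $A$ be the
cycle of $\cE/\cG$. Let $W$ be an effective divisor with
$\cE(-W)\subset\cG$. Let $c$ be an integer such that $\cE(cH-B)$ and
$\cG^*(cH-B)$ are generated in codimension one for all divisors
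$0\le B\le W$. Then for every $D$,
\[
 \lambda_A(D-cH)\le h(\cE(D))-h(\cG(D))\le\lambda_A(D+cH).
\]
\end{lemma}

\begin{proof}
We use a different filtration for each inequality. Choose a chain of divisors
from $0$ to $W$ in which each step adds one prime divisor.

For the lower bound, consider the sheaves $\cG+\cE(-B)$ as $B$ runs through
the chain. They lead from $\cE$ to $\cG$. Two consecutive ones,
\[
 \cE'=\cG+\cE(-B-S)\subset\cE''=\cG+\cE(-B),
\]
differ only at $S$. The quotient $\cE''_S/\cE'_S$ is a $k(S)$-vector space,
say of dimension $s$, and it is generated by the image of $\cE(-B)$. So there
are global sections $\sigma_1,\dots,\sigma_s$ of $\cE''(cH)$ whose images
form a basis of $\cE''(cH)_S/\cE'(cH)_S$. The map
\[
 H^0(D-cH)^{\oplus s}\longrightarrow H^0(\cE''(D))/H^0(\cE'(D)),\qquad
 (f_j)\longmapsto\textstyle\sum f_j\sigma_j,
\]
has kernel $H^0(D-cH-S)^{\oplus s}$. Hence
$h(\cE''(D))-h(\cE'(D))\ge s\,\Delta_S(D-cH)$. The numbers $s$ that belong to
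a given $S$ add up to $\ell(\cE_S/\cG_S)$. Summing over the chain gives the
lower bound.

For the upper bound, consider the sheaves $\cE\cap\cG(B)$. They lead from
$\cG$ to $\cE$. For two consecutive ones,
\[
 \cE'=\cE\cap\cG(B-S)\subset\cE''=\cE\cap\cG(B),
\]
the quotient $\cE''_S/\cE'_S$ is a subspace of $\cG(B)\otimes k(S)$, say of
dimension $s$. Since $\cG^*(cH-B)$ is generated in codimension one, there are
maps $\psi_1,\dots,\psi_s:\cG(B)\to\cO_X(cH)$ that are jointly injective on
this subspace. They induce an injection
\[
 H^0(\cE''(D))/H^0(\cE'(D))\longrightarrow
 \bigl(H^0(D+cH)/H^0(D+cH-S)\bigr)^{\oplus s}.
\]
Hence $h(\cE''(D))-h(\cE'(D))\le s\,\Delta_S(D+cH)$, and we sum as before.
\end{proof}

Choose integers $b_0,b_1\ge0$ such that $(\pi_*\cO_X)(b_0)$ is globally
generated and $\cO_X(b_1H-B)$ is globally generated for all $0\le B\le Z$. We
fix
\begin{equation}\label{defc}
 c=n+1+b_0+b_1 .
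\end{equation}
In the next lemma, the containment in (a) is a form of the discriminant trick
of Hochster and Huneke \cite[Section~6]{HH}. The cycle in (a) refines the
computation of the class of a Frobenius push-forward in \cite{Ku}.

\begin{lemma}\label{frob}
Assume that $k$ has characteristic $p>0$. Let $F$ be the absolute Frobenius
map and let $q=p^e$ with $e\geq1$. Put $\cE=F^e_*\cO_X$ and
$\cG=\pi^*F^e_*\cO_{\PP^n}$.

$(a)$ We have $\cE(-Z)\subset\cG\subset\cE$, and the cycle of $\cE/\cG$ is
$\frac12(q^n-q^{n-1})Z$.

$(b)$ We have $\cG\cong\bigoplus_{i=1}^{q^n}\cO_X(-a_iH)$, where
$0\le a_i\le n$ and $\sum a_i=\frac{n+1}2(q^n-q^{n-1})$.

$(c)$ For $0\le B\le Z$, the sheaves $\cE(cH-B)$ and $\cG^*(cH-B)$ are
generated in codimension one.
\end{lemma}

\begin{proof}
(a) The natural map $\cG\to\cE$ is an isomorphism where $\pi$ is \'etale, so
it is injective. Put $\ell_S=\ell(\cE_S/\cG_S)$. We work on the smooth locus
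of $X$. There are inclusions
\begin{equation}\label{chain}
 \pi^*F^e_*\omega_{\PP^n}\subset F^e_*\pi^*\omega_{\PP^n}\subset F^e_*\omega_X .
\end{equation}
The first has colength $\ell_S$ at $S$, because $\omega_{\PP^n}$ is locally
trivial. The second has colength $q^{n-1}\rho_S$, because
$[k(S)^{1/q}:k(S)]=q^{n-1}$.

The Cartier operator identifies $F^e_*\omega_X$ with $\cE^*\otimes\omega_X$.
Likewise, it identifies $\pi^*F^e_*\omega_{\PP^n}$ with
$\cG^*\otimes\pi^*\omega_{\PP^n}=\cG^*(-Z)\otimes\omega_X$. These
identifications agree at the generic point, since the Cartier operator
commutes with \'etale pull-back. So (\ref{chain}) gives
$\cG^*(-Z)\subset\cE^*$, that is, $\cE(-Z)\subset\cG$. It also shows that the
total colength in (\ref{chain}) is $q^n\rho_S-\ell_S$. Therefore
$\ell_S+q^{n-1}\rho_S=q^n\rho_S-\ell_S$, as required.

(b) For any integer $b$, decomposition by monomials gives
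\[
 F^e_*\cO_{\PP^n}(-b)\cong\bigoplus_\alpha
 \cO_{\PP^n}\bigl(-(|\alpha|+b)/q\bigr),
\]
where $\alpha$ runs over the elements of $\{0,\dots,q-1\}^{n+1}$ for which
$q$ divides $|\alpha|+b$. Take $b=0$. Each coordinate of $\alpha$ is then
equidistributed in $\{0,\dots,q-1\}$, so the average of $|\alpha|/q$ is
$(n+1)(q-1)/2q$.

(c) The sheaf $\pi_*\cE=F^e_*\pi_*\cO_X$ is a quotient of a direct sum of
copies of $F^e_*\cO_{\PP^n}(-b_0)$. By the decomposition above,
$(\pi_*\cE)(n+1+b_0)$ is globally generated. Since $\pi$ is finite, so is
$\cE((n+1+b_0)H)$. The sheaf $\cG^*$ is globally generated by (b). Now
multiply by sections of $\cO_X(b_1H-B)$.
\end{proof}

\begin{proposition}\label{compare}
In any characteristic, every divisor $D$ satisfies
\[
 \tfrac12\lambda_Z(D-cH)-\tfrac{n+1}2\Delta_H(D)\;\le\; v(D)-h(D)\;\le\;
 \tfrac12\lambda_Z(D+cH)-\tfrac{n+1}2\Delta_H(D-nH).
\]
\end{proposition}

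\begin{proof}
Suppose that $k$ has characteristic $p>0$, and use the notation of
Lemma~\ref{frob}. We have $\cE(D)=F^e_*\cO_X(qD)$, so $h(\cE(D))=h(qD)$. By
Lemma~\ref{squeeze},
\[
 \frac{q^n-q^{n-1}}2\lambda_Z(D-cH)\le h(qD)-\sum_ih(D-a_iH)\le
 \frac{q^n-q^{n-1}}2\lambda_Z(D+cH).
\]
By Lemma~\ref{mono}(b),
\[
 a_i\Delta_H(D-nH)\le h(D)-h(D-a_iH)\le a_i\Delta_H(D).
\]
Combine these inequalities, divide by $q^n$, and let $q$ tend to infinity.
The case of characteristic zero is deduced from this one in
Section~\ref{charzero}.
\end{proof}

Put $\Psi(D)=\frac12\lambda_Z(D)-\frac{n+1}2\Delta_H(D)$. Apply
Proposition~\ref{compare} to $D+B$, and apply Lemma~\ref{osc} to each term of
the two bounds. We obtain an integer $\gamma\ge1$ such that
\begin{equation}\label{key}
 |v(D+B)-h(D+B)-\Psi(D)|\le\gamma\,\Omega_D(b+\gamma)
\end{equation}
for all $D$, all $b\ge0$, and all $b$-bounded $B$.

So far no positivity has been used. Let $0<\varepsilon\le1$ be rational and
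let $m$ be a positive integer. We call a divisor $D$
{\em $(\varepsilon,m)$-big} if $\deg D\le m$ and $D-\varepsilon mH$ is
$\QQ$-linearly equivalent to an effective $\QQ$-divisor. In that case $D$ is
big, and $ND$ is $(\varepsilon,Nm)$-big for all $N\ge1$. Conversely, let $L$
be big. Then $h(NL-H)>0$ for large $N$ by Lemma~\ref{mono}(c). So $L$ is
$(\varepsilon,\deg L)$-big for some $\varepsilon$.

The next lemma bounds a second difference of the volume. For complex
projective manifolds it is contained in the $C^{1,1}$ regularity theorem of
Cao and Tosatti~\cite{CT}. We include a proof, which uses only monotonicity
and homogeneity.

\begin{lemma}\label{volume}
Let $D$ be $(\varepsilon,m)$-big, and let $T$ be an integer with
$1\le T\le\varepsilon m$. Then
\[
 v(D+TH)-2v(D)+v(D-TH)\le 2^nC_0\,\varepsilon^{-1}T^2m^{n-2}.
\]
\end{lemma}

\begin{proof}
For a $\QQ$-divisor $D'$ put $\varphi(D')=v(D')-v(D'-TH)$. This is the limit
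of $N^{-n}\sum_{j=0}^{NT-1}\Delta_H(ND'-jH)$ over sufficiently divisible $N$.
By Lemma~\ref{mono}, $\varphi$ does not decrease when an effective
$\QQ$-divisor is added, and $\varphi(D)\le C_0Tm^{n-1}$.

Let $\theta=T/(\varepsilon m)$, so that $0<\theta\le1$. The difference
$(1+\theta)D-(D+TH)=\theta(D-\varepsilon mH)$ is effective up to $\QQ$-linear
equivalence. Hence
\[
 \varphi(D+TH)\le\varphi((1+\theta)D)
 \le v((1+\theta)D)-v((1+\theta)(D-TH))=(1+\theta)^n\varphi(D).
\]
The quantity to be estimated is $\varphi(D+TH)-\varphi(D)$, and it is
therefore at most $2^n\theta\,\varphi(D)$.
\end{proof}

\begin{proposition}\label{small}
For each $\varepsilon$ there is a constant $C$ such that
\[
 \Omega_D(t)\le C\,t\,(m+t)^{n-2}
\]
for all $m$, all $(\varepsilon,m)$-big divisors $D$, and all integers
$t\ge1$.
\end{proposition}

\begin{proof}
The constants $C_1,C_2,C_3$ below do not depend on $D$, $m$ or $t$. Put
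$u(t)=\Omega_D(t)/t$.

First let $t>\varepsilon m/2$. By Lemma~\ref{mono}(c),
\[
 \Omega_D(t)\le\Delta_H(D+tH)\le C_0(m+t\deg H)^{n-1}\le C_1t(m+t)^{n-2}.
\]
This proves the assertion for such $t$. It also gives
\begin{equation}\label{start}
 u(t)\le C_2m^{n-2}\qquad\text{for }\varepsilon m/2<t\le3\varepsilon m/2 .
\end{equation}

Next let $24\gamma\le t\le\varepsilon m/2$. We have
\[
 h(D+2tH)-2h(D)+h(D-2tH)
 =\sum_{j=1}^{2t}\bigl(\Delta_H(D+jH)-\Delta_H(D-(j-1)H)\bigr).
\]
Every summand is nonnegative, and those with $j>t$ are at least
$\Omega_D(t)$. So the left side is at least $t\,\Omega_D(t)$. On the other
hand, apply (\ref{key}) with $B=0$ and $B=\pm2tH$. The term $\Psi(D)$ cancels
in the second difference. Together with Lemma~\ref{volume} for $T=2t$, this
gives
\[
 t\,\Omega_D(t)\le C_3t^2m^{n-2}+4\gamma\,\Omega_D(2t+\gamma)
 \le C_3t^2m^{n-2}+4\gamma\,\Omega_D(3t).
\]
Divide by $t^2$. Since $12\gamma/t\le\frac12$, we obtain
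\[
 u(t)\le C_3m^{n-2}+\tfrac12u(3t).
\]
Starting from (\ref{start}), descending induction on $t$ shows that
$u(t)\le\max(C_2,2C_3)\,m^{n-2}$ in this range.

The assertion now holds for all $t\ge24\gamma$. For smaller $t$ it follows,
with a larger constant, from $\Omega_D(t)\le\Omega_D(24\gamma)$.
\end{proof}

We can now construct the analogue of the homomorphism $\tau$ of
Theorem~\ref{HK}.

\begin{lemma}\label{tau}
$(a)$ For every big divisor $L$ and every prime divisor $S$, the limit
\[
 \tau_L(S)=\lim_{N\to\infty}\Delta_S(NL)/N^{n-1}=\vol_{X|S}(L)/(n-1)!
\]
exists. We extend $\tau_L$ linearly to $\QQ$-divisors.

$(b)$ Fix $\varepsilon$ and a $\QQ$-divisor $A$. Uniformly for
$(\varepsilon,m)$-big divisors $D$,
\[
 \lambda_A(D)=\tau_D(A)+O(m^{n-2}),\qquad
 v(D+A)=v(D)+\tau_D(A)+O(m^{n-2}).
\]

$(c)$ The map $\tau_L$ vanishes on principal divisors, and
$\tau_L(L)=n\,v(L)$.
\end{lemma}

\begin{proof}
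Let $A$ be a divisor, let $D$ be $(\varepsilon,m)$-big, and let $N\ge1$. Go
from $ND$ to $ND+NA$ by repeating $N$ times the steps in the proof of
Lemma~\ref{linear}. There are $O(N)$ steps. Each changes $h$ by
$\pm\Delta_S(ND+B)$, where $B$ is $Nb$-bounded for an integer $b$ that
depends only on $A$. By Lemma~\ref{osc} and Proposition~\ref{small}, applied
to the $(\varepsilon,Nm)$-big divisor $ND$,
\[
 \Delta_S(ND+B)=\Delta_S(ND)+O\bigl(N(Nm)^{n-2}\bigr).
\]
Hence $h(ND+NA)-h(ND)=N\lambda_A(ND)+O(N^nm^{n-2})$. By (\ref{key}) and
Proposition~\ref{small}, the same formula holds with $v$ in place of $h$.
Dividing by $N^n$, we get
\begin{equation}\label{scale}
 v(D+A)-v(D)=N^{1-n}\lambda_A(ND)+O(m^{n-2}),
\end{equation}
with a constant independent of $D$, $m$ and $N$.

Let $L$ be big and put $x_M=M^{1-n}\Delta_S(ML)$. Take $A=S$ and $D=ML$ in
(\ref{scale}), and compare with the case $N=1$. This gives
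$|x_{MN}-x_M|\le C/M$ for all $M$ and $N$. So $|x_M-x_N|\le C/M+C/N$, which
proves (a).

For integral $A$, part (b) follows from (\ref{scale}) by taking $N=1$ and by
letting $N\to\infty$. If $rA$ is integral, the first formula follows by
linearity. For the second, use $v(D+A)=r^{-n}v(rD+rA)$ and
$\tau_{rD}=r^{n-1}\tau_D$.

Finally, (b) with $D=ML$ gives
\begin{equation}\label{deriv}
 v(L+A/M)=v(L)+\tau_L(A)/M+O(M^{-2}),
\end{equation}
and (c) follows.
\end{proof}

By (\ref{deriv}), $\tau_L$ is the derivative of $v$ at $L$. For Cartier
divisors, differentiability of the volume is known from \cite{BFJ,LM}, and
from \cite{C2} in arbitrary characteristic. In the notation of the
introduction, $\tau_L(A)=\langle L^{n-1}\rangle\cdot A/(n-1)!$.

\begin{theorem}\label{uniform}
Let $X$ be a normal projective variety of dimension $n\ge2$, and let $\cE$ be
a reflexive sheaf of rank $r>0$. Fix $\varepsilon$. Uniformly for all $m$ and
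all $(\varepsilon,m)$-big Weil divisors $D$,
\begin{align*}
 h^0(X,\cE(D))
 &=r\,v(D)+\tau_D\bigl(c_1(\cE)-\tfrac r2K_X\bigr)+O(m^{n-2})\\
 &=\frac r{n!}\vol\Bigl(D+\frac{c_1(\cE)}r-\frac{K_X}2\Bigr)+O(m^{n-2}).
\end{align*}
In particular, for every big Weil divisor $L$,
\[
 h^0(X,\cE(mL))=r\,v(L)\,m^n+\tau_L\bigl(c_1(\cE)-\tfrac r2K_X\bigr)m^{n-1}
 +O(m^{n-2}).
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{small}, $\Omega_D(t)=O(m^{n-2})$ for each fixed $t$. So
(\ref{key}) with $B=0$ gives $h(D)=v(D)-\Psi(D)+O(m^{n-2})$.
Lemma~\ref{linear} with $A=-H$ gives $\Delta_H(D)=\lambda_H(D)+O(m^{n-2})$.
Since $Z-(n+1)H$ is a canonical divisor, Lemma~\ref{tau} yields
\begin{equation}\label{rankone}
 h(D)=v(D)-\tfrac12\tau_D(K_X)+O(m^{n-2}).
\end{equation}

Choose an integer $a$ and an inclusion $\cG=\cO_X(-aH)^{\oplus r}\subset\cE$.
Let $A$ be the cycle of $\cE/\cG$. Then $\cE(-A)\subset\cG$ and
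$c_1(\cE)=A-raH$. Apply Lemma~\ref{squeeze} with $W=A$ and a sufficiently
large twist. By Lemmas~\ref{osc}, \ref{linear} and \ref{tau},
\begin{align*}
 h(\cE(D))&=r\,h(D-aH)+\lambda_A(D)+O(m^{n-2})\\
 &=r\,h(D)+\tau_D(c_1(\cE))+O(m^{n-2}).
\end{align*}
With (\ref{rankone}), this proves the first formula. The second follows from
Lemma~\ref{tau}(b). For the last assertion take $D=mL$, which is
$(\varepsilon,m\deg L)$-big for a fixed $\varepsilon$.
\end{proof}

The passage from normal varieties to varieties regular in codimension one
follows \cite[Lemma~3.1 and Theorem~3.2]{CK}. On such a variety, $K_X$ and
$c_1(\cF)$ are defined on the smooth locus.

\begin{theorem}\label{main}
Let $X$ be a projective variety of dimension $n\ge2$ over an algebraically
closed field, and assume that $X$ is regular in codimension one. Let $L$ be a
big Cartier divisor, and let $\cF$ be a torsion free coherent sheaf of rank
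$r>0$. Then the expansion {\rm(\ref{formula})} holds.
\end{theorem}

\begin{proof}
The normalization $\nu:\overline X\to X$ is an isomorphism outside a closed
set of dimension at most $n-2$. Let $\cE$ be the reflexive hull of
$\nu^*\cF$. The map $\cF\to\nu_*\cE$ is injective, and its cokernel $\cG$ has
support of dimension at most $n-2$. So $h^0(\cG(mL))=O(m^{n-2})$, and
\[
 h^0(X,\cF(mL))=h^0(\overline X,\cE(m\nu^*L))+O(m^{n-2}).
\]
Apply the same argument to $\cO_X$ and to the ideal sheaves of prime
divisors. It shows that $L$ and $\nu^*L$ have the same volume and the same
restricted volumes. Under $\nu$, the canonical classes correspond, and so do
$c_1(\cF)$ and $c_1(\cE)$. The result follows from Theorem~\ref{uniform}.
\end{proof}

\section{Additive Error and Other Applications}\label{appl}

Following \cite{CK}, we call the alternating sum of the Hilbert functions in
a short exact sequence its {\em additive error}. In our setting it is the
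rank of a connecting map. Since the rank and $c_1$ are additive,
Theorem~\ref{main} gives the following bound, even though the target of this
map may have dimension of order $m^n$.

\begin{corollary}
Let $X$ and $L$ be as in Theorem~\ref{main}, and let
$0\to\cF_1\to\cF_2\to\cF_3\to0$ be an exact sequence of torsion free coherent
sheaves. Then the connecting map $H^0(\cF_3(mL))\to H^1(\cF_1(mL))$ has rank
$O(m^{n-2})$.
\end{corollary}

Next we take $D=mK_X$ in Theorem~\ref{uniform}. In characteristic zero, the
resulting formula can also be obtained from the canonical model \cite{BCHM}.
Our proof does not need that model and works in every characteristic.

\begin{corollary}
Let $X$ be a smooth projective variety of general type and dimension
$n\ge2$. Its plurigenera satisfy
\[
 h^0(X,mK_X)=\frac{\vol(K_X)}{n!}\Bigl(m-\frac12\Bigr)^n+O(m^{n-2}).
\]
\end{corollary}

The Riemann-Roch problem has a local form, which was studied in dimension two
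in \cite{CS}. The graded algebra of the filtration below need not be
Noetherian.

\begin{corollary}
Let $(R,\fm)$ be the local ring of a closed point on a normal variety of
dimension $n\ge2$. Let $w_1,\dots,w_s$ be $\mathbb Z$-valued divisorial
valuations centered at $\fm$, and let $a_1,\dots,a_s$ be positive integers.
Put $I_m=\{f\in R: w_i(f)\ge ma_i\text{ for all }i\}$. Then there are real
numbers $\alpha$ and $\beta$ such that
\[
 \ell(R/I_m)=\alpha m^n+\beta m^{n-1}+O(m^{n-2}).
\]
\end{corollary}

\begin{proof}
We may assume that $R=\cO_{X,x}$ with $X$ normal and projective, and that the
$w_i$ are distinct. Choose a projective birational morphism $\mu:Y\to X$,
with $Y$ normal, such that $w_i=\ord_{E_i}$ for prime divisors
$E_i\subset Y$. Put $a=\max a_i$ and $L=(a+1)\mu^*H-\sum a_iE_i$.

Since $I_m\supset\fm^{am}$ and $H$ is very ample, the evaluation map
$H^0(X,m(a+1)H)\to R/I_m$ is surjective. Its kernel is $H^0(Y,mL)$. This
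kernel contains $f^{am}H^0(X,mH)$ for any nonzero section $f$ of $H$ that
vanishes at $x$. So $L$ is big. Now apply Theorem~\ref{uniform} to $(a+1)H$
on $X$ and to $L$ on $Y$, and subtract.
\end{proof}

Our last application concerns K-stability. Let $X$ be smooth, and assume that
$L=-K_X$ is big. Let $E$ be a prime divisor on a normal projective birational
model $\mu:Y\to X$, and let $A_X(E)$ be its log discrepancy. The numbers
\[
 S_m(E)=\frac1{m\,h^0(X,mL)}\sum_{j\ge1}h^0(Y,m\mu^*L-jE)
\]
and their limit $S(E)$ are the expected vanishing orders of \cite{FO,BJ}.
Suppose that $X$ is Fano and that the filtration defined by $E$ is finitely
generated. Fujita~\cite{Fu} showed that the Donaldson-Futaki invariant, which
is the next term in the expansion of $S_m(E)$, is then proportional to
$A_X(E)-S(E)$. We show that this expansion holds for every $E$.

\begin{corollary}
Let $X$ be a smooth projective variety of dimension $n\ge2$ with $-K_X$ big.
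For every prime divisor $E$ over $X$,
\[
 S_m(E)=S(E)-\frac{A_X(E)-S(E)}{2m}+O(m^{-2}).
\]
\end{corollary}

\begin{proof}
Let $\cY$ be the normalized blow-up of $Y\times\PP^1$ along $E\times\{0\}$,
and let $W$ be the exceptional prime divisor that dominates $E\times\{0\}$.
If $t$ is the coordinate on $\PP^1$, then
$\ord_W(\sum f_it^i)=\min_i(\ord_Ef_i+i)$. Write $L$ and $P$ for the
pull-backs to $\cY$ of $-K_X$ and of $X\times\{\infty\}$. Then
\[
 K_{\cY}\sim-L-2P+A_X(E)W+G,
\]
where the components of $G$ are exceptional over $X\times\PP^1$ and different
from $W$.

Put $d_{m,j}=h^0(Y,m\mu^*L-jE)$ for $j\ge0$, and $d_{m,j}=d_{m,0}$ for $j<0$.
Decomposing sections by powers of $t$, we find for $a,b\ge0$ that
\begin{equation}\label{weights}
 h^0(\cY,mL+aP-bW)=\sum_{j=b-a}^{b}d_{m,j}.
\end{equation}
Choose a positive integer $a$ such that $d_{m,j}=0$ whenever $m\ge1$ and
$j\ge am$. Put $\cL=L+aP-aW$. Then $h^0(\cY,m\cL)=\sum_{j\ge0}d_{m,j}$.
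Since $\mu^*L$ is big, $N\mu^*L-E$ is linearly equivalent to an effective
divisor for some $N$. So $d_{m,j}\ge d_{m-jN,0}$, and it follows that $\cL$
is big.

By Theorem~\ref{uniform} on $\cY$, for every divisor $B$ the number
$\tau_{\cL}(B)$ is the limit of $(h^0(m\cL+B)-h^0(m\cL))/m^n$. Adding a
component of $G$ produces no new sections, so $\tau_{\cL}(G)=0$. By
(\ref{weights}), adding $P$ or $W$ increases $h^0(m\cL)$ by $d_{m,0}$. So
$\tau_{\cL}(P)=\tau_{\cL}(W)=V$, where $V=\vol(-K_X)/n!$. Write
$v(\cL)=\sigma V$. Lemma~\ref{tau}(c) gives
$\tau_{\cL}(L)=\tau_{\cL}(\cL)=(n+1)\sigma V$. Theorem~\ref{uniform}, applied
on $\cY$ and on $X$, now yields
\begin{align*}
 \sum_{j\ge0}d_{m,j}
 &=V\Bigl(\sigma m^{n+1}+\frac{(n+1)\sigma+2-A_X(E)}2\,m^n\Bigr)+O(m^{n-1}),\\
 d_{m,0}&=V\Bigl(m^n+\frac n2\,m^{n-1}\Bigr)+O(m^{n-2}).
\end{align*}
Subtract the second line from the first and divide by $m\,d_{m,0}$. We get
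$S_m(E)=\sigma-(A_X(E)-\sigma)/2m+O(m^{-2})$. In particular $\sigma=S(E)$.
\end{proof}

\section{Appendix: Varieties of Characteristic Zero}\label{charzero}

We complete the proof of Proposition~\ref{compare}. Only
Section~\ref{prelim} and the case of positive characteristic are used. We do
not assume in advance that the volume behaves well under reduction modulo
$p$. The point is that the integer $c$ of (\ref{defc}) does not depend on
$p$.

Let $k$ have characteristic zero, and fix a divisor $D$. Let $\Lambda$ be the
group generated by the prime components of $D$, $H$ and $Z$. The variety $X$,
the map $\pi$ and these finitely many prime divisors have models over a
finitely generated subring $T\subset k$. For $s\in\Spec T$, a subscript $s$
denotes the geometric fiber. By generic flatness and constructibility
\cite[\S9]{EGA}, after inverting one element of $T$ the following hold for
all $s$.
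\begin{itemize}
\item The fiber $X_s$ is a normal projective variety of dimension $n$, the
divisor $H_s$ is very ample, and $\pi_s$ is finite and generically \'etale.
\item The chosen prime divisors specialize to distinct prime divisors, and
$Z_s$ is the ramification divisor of $\pi_s$.
\item The global generation conditions that define $b_0$ and $b_1$ hold on
$X_s$.
\end{itemize}
Thus Proposition~\ref{compare} holds on the fiber over every closed point of
$\Spec T$, with the same integer $c$.

Let $D'\in\Lambda$. Over a dense open subset of $\Spec T$, the sheaf
$\cO_X(D')$ has a flat model with fibers $\cO_{X_s}(D'_s)$. By generic base
change, $h(D'_s)=h(D')$ on a smaller dense open subset. For a given $N\ge1$,
the inequalities of Proposition~\ref{compare} for $ND$ involve the values of
$h$ at only finitely many elements of $\Lambda$. So there is a dense open
subset $U_N\subset\Spec T$ whose closed points $s$ satisfy
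\begin{equation}\label{reduction}
 l_N\le N^nv(D_s)-h(ND)\le r_N .
\end{equation}
Here $h(ND)$ and the two bounds
\begin{align*}
 l_N&=\tfrac12\lambda_Z(ND-cH)-\tfrac{n+1}2\Delta_H(ND),\\
 r_N&=\tfrac12\lambda_Z(ND+cH)-\tfrac{n+1}2\Delta_H(ND-nH)
\end{align*}
are computed on $X$.

Choose closed points $s_j\in U_1\cap\dots\cap U_j$. The numbers $v(D_{s_j})$
are bounded, by (\ref{reduction}) for $N=1$. Let $w$ be the limit of a
convergent subsequence. Then
\[
 l_N\le N^nw-h(ND)\le r_N\qquad\text{for every }N\ge1 .
\]
For a prime divisor $S$ and any divisor $D'$ we have
$0\le\Delta_S(D')\le(\deg S)\Delta_H(D')$, because $(\deg S)H-S$ is linearly
equivalent to an effective divisor. So $l_N$ and $r_N$ are $O(N^{n-1})$ by
Lemma~\ref{mono}(c). Dividing by $N^n$, we conclude that $w=v(D)$. The case
$N=1$ is then the assertion of Proposition~\ref{compare}. \qed

\begin{thebibliography}{99}

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan,
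{\em Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. {\bf 23} (2010).

\bibitem{BJ} H.~Blum and M.~Jonsson,
{\em Thresholds, valuations, and K-stability}, Adv. Math. {\bf 365} (2020).

\bibitem{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson,
{\em Differentiability of volumes of divisors and a problem of Teissier},
J. Algebraic Geom. {\bf 18} (2009).

\bibitem{CT} J.~Cao and V.~Tosatti,
{\em Regularity of the volume function}, preprint.

\bibitem{CK} C-Y.~J.~Chan and K.~Kurano,
{\em Hilbert-Kunz functions over rings regular in codimension one},
Comm. Algebra {\bf 44} (2016).

\bibitem{Ch} H.~Chen,
{\em Majorations explicites des fonctions de Hilbert-Samuel g\'eom\'etrique
et arithm\'etique}, Math. Z. {\bf 279} (2015).

\bibitem{C1} S.~D.~Cutkosky,
{\em Zariski decomposition of divisors on algebraic varieties},
Duke Math. J. {\bf 53} (1986).

\bibitem{C2} S.~D.~Cutkosky,
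{\em Teissier's problem on inequalities of nef divisors},
J. Algebra Appl. {\bf 14} (2015).

\bibitem{CS} S.~D.~Cutkosky and V.~Srinivas,
{\em On a problem of Zariski on dimensions of linear systems},
Ann. of Math. {\bf 137} (1993).

\bibitem{ELMNP} L.~Ein, R.~Lazarsfeld, M.~Musta\c t\u a, M.~Nakamaye and
M.~Popa, {\em Restricted volumes and base loci of linear series},
Am. J. Math. {\bf 131} (2009).

\bibitem{Fu} K.~Fujita,
{\em A valuative criterion for uniform K-stability of $\QQ$-Fano varieties},
J. Reine Angew. Math. {\bf 751} (2019).

\bibitem{FO} K.~Fujita and Y.~Odaka,
{\em On the K-stability of Fano varieties and anticanonical divisors},
Tohoku Math. J. {\bf 70} (2018).

\bibitem{FKL} M.~Fulger, J.~Koll\'ar and B.~Lehmann,
{\em Volume and Hilbert function of $\mathbb R$-divisors},
Michigan Math. J. {\bf 65} (2016).

\bibitem{EGA} A.~Grothendieck,
{\em \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie},
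Publ. Math. IH\'ES {\bf 28} (1966).

\bibitem{HH} M.~Hochster and C.~Huneke,
{\em Tight closure, invariant theory, and the Brian\c con-Skoda theorem},
J. Amer. Math. Soc. {\bf 3} (1990).

\bibitem{HMM} C.~Huneke, M.~McDermott and P.~Monsky,
{\em Hilbert-Kunz functions for normal rings},
Math. Res. Lett. {\bf 11} (2004).

\bibitem{KK} K.~Kaveh and A.~G.~Khovanskii,
{\em Newton-Okounkov bodies, semigroups of integral points, graded algebras
and intersection theory}, Ann. of Math. {\bf 176} (2012).

\bibitem{KM} J.~Koll\'ar and T.~Matsusaka,
{\em Riemann-Roch type inequalities}, Am. J. Math. {\bf 105} (1983).

\bibitem{Ku} K.~Kurano,
{\em The singular Riemann-Roch theorem and Hilbert-Kunz functions},
J. Algebra {\bf 304} (2006).

\bibitem{LM} R.~Lazarsfeld and M.~Musta\c t\u a,
{\em Convex bodies associated to linear series},
Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009).

\bibitem{Li} C.~Li,
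{\em K-stability and Fujita approximation}, preprint (2021).

\bibitem{Ma} T.~Matsusaka,
{\em On numerically effective divisors with positive self-intersection
numbers}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. {\bf 38} (1991).

\bibitem{Mo} P.~Monsky,
{\em The Hilbert-Kunz function}, Math. Ann. {\bf 263} (1983).

\bibitem{N} N.~Nakayama,
{\em Zariski-decomposition and abundance}, MSJ Memoirs {\bf 14} (2004).

\bibitem{Z} O.~Zariski,
{\em The theorem of Riemann-Roch for high multiples of an effective divisor
on an algebraic surface}, Ann. of Math. {\bf 76} (1962).

\end{thebibliography}

\end{document}
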